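\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\m}{\mathfrak m}
\newcommand{\pH}{{}^pH}
\newcommand{\Rps}{R^{\mathrm{ps}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\im}{im}
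\DeclareMathOperator{\tr}{tr}

\title[The decomposition theorem in positive characteristic]{Density of arithmetic local systems and the decomposition theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the decomposition theorem, the relative hard Lefschetz theorem and the semisimplicity of graded nearby cycles for all semisimple $\ell$-adic perverse sheaves in characteristic $p\neq\ell$, with no assumption of arithmetic or geometric origin. We deduce this from the Strong Conjecture of Esnault and Kerz on the density of arithmetic local systems, which we prove in full. We also prove de Jong's conjecture for every $\ell\ne p$, including $\ell=2$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p\ne\ell$ are primes and $q$ is a power of $p$. A variety is a separated scheme of finite type over a field, and functors on sheaves are derived. We write $\cO$ for the ring of integers of a finite extension $E\subset\Ql$ of $\mathbb Q_\ell$, and $\F$ for its residue field. Frobenius elements are geometric.

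\subsection{Results}
The first result is Kashiwara's conjecture in positive characteristic, as formulated by Drinfeld \cite[1.2, 1.7]{Dri}.

\begin{thmA}
Let $k$ be an algebraically closed field of characteristic $p$, let $f\colon X\to Y$ be a morphism of $k$-varieties, and let $M$ be a semisimple perverse $\Ql$-sheaf on $X$.
\begin{enumerate}
\item If $f$ is proper, then $f_*M\cong\bigoplus_i\pH^i(f_*M)[-i]$, and every $\pH^i(f_*M)$ is semisimple.
\item If $f$ is projective and $\eta$ is the Chern class of a relatively ample line bundle, then $\eta^i\colon\pH^{-i}(f_*M)\to\pH^i(f_*M)(i)$ is an isomorphism for all $i\ge0$.
\item If $Y=\A^1$, then the graded pieces of the monodromy filtration on the nearby cycles $\Psi_fM$ are semisimple.
\end{enumerate}
\end{thmA}

In particular, hard Lefschetz holds for every semisimple $\Ql$-local system on a smooth projective $k$-variety.

Now let $X_0$ be a smooth geometrically connected variety over $\F_q$. Put $X=X_0\otimes\overline\F_q$, and let $\bar\rho\colon\pi_1(X)\to\GL_r(\F)$ be continuous. Let $\mathcal S_{\bar\rho}$ be the set of isomorphism classes of continuous semisimple representations $\pi_1(X)\to\GL_r(\Ql)$ with semisimplified reduction $\bar\rho^{\rm ss}$. It carries the Noetherian Zariski topology of \cite[\S2]{EK22}. After enlarging $\F_q$, the Frobenius $\Phi$ acts on $\mathcal S_{\bar\rho}$. Its periodic points are called \emph{arithmetic}. The second result is the Strong Conjecture of Esnault and Kerz \cite[Conjecture 3.3]{EK22}.

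\begin{thmB}
If $Z\subset\mathcal S_{\bar\rho}$ is Zariski closed and $\Phi^n(Z)=Z$ for some $n>0$, then the arithmetic points of $Z$ are Zariski dense in $Z$.
\end{thmB}

The third result is de Jong's conjecture \cite[Conjecture 2.3]{dJ}.

\begin{thmC}
Let $X_0$ be a normal geometrically connected variety over $\F_q$, and let $\rho\colon\pi_1(X_0)\to\GL_r(\F((t)))$ be continuous. Then $\rho(\pi_1(X))$ is finite.
\end{thmC}

\subsection{What was known}
In characteristic zero, the analogue of Theorem A is due to Simpson, Sabbah and Mochizuki \cite{Sim,Sab,Moc}. Drinfeld \cite{Dri} also deduced it from de Jong's conjecture. He states in \cite[1.7, 1.8]{Dri} that he cannot treat characteristic $p$, even granting that conjecture.

In characteristic $p$, Theorem A was known for \emph{arithmetic} $M$. This combines the work of Deligne, Beilinson, Bernstein and Gabber \cite{Del,BBD,BB} with Lafforgue's purity theorem \cite{Laf}; see Zurbuchen \cite{Zur} for a recent treatment over general fields. Beyond the arithmetic case, Esnault and Kerz proved hard Lefschetz for rank one twists of arithmetic sheaves \cite[Theorem 5.4]{EK21}.

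They also proved Theorem B in the following cases \cite{EK21,EK22}:
\begin{itemize}
\item $r=1$, and $X$ is proper or a torus;
\item $r=2$, $\bar\rho$ is tame, and $X=\mathbb P^1\setminus\{0,1,\infty\}$;
\item $Z=\mathcal S_{\bar\rho}$, $X$ is a curve, $\bar\rho$ is absolutely irreducible, and $\ell>2$.
\end{itemize}
They sketched how Theorem B should imply Theorem A(2), leaving a constructibility statement unproved \cite[\S9.1]{EK22}.

Theorem C is due to de Jong for $r\le2$, to B\"ockle and Khare \cite{BK} under hypotheses on the residual representation, and to Gaitsgory \cite{Gai} for $\ell\neq2$. The general case with $\ell=2$ is new. Our proof treats all $\ell$ at once and does not use the geometric Langlands correspondence. For odd $\ell$, the reader may replace Section \ref{s:dJ} by \cite{Gai}.

\subsection{Method}
Theorem C implies that the fixed scheme of $\Phi^N$ on a deformation space is finite over $\cO$. On a formally smooth space it is then a flat complete intersection, and so has points in characteristic zero. This is the argument of \cite{dJ,Dri,EK22}. It fails on singular spaces, and the singularities of a Frobenius-stable subspace cannot be controlled.

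In Section \ref{s:alg} we show that on any integral space the fixed scheme is a complete intersection \emph{up to an error that is bounded independently of $N$}. The fixed ideals tend to zero as $N$ becomes more divisible, so this error is harmless.

Section \ref{s:dJ} proves Theorem C by a converse theorem with coefficients in characteristic $\ell$. Section \ref{s:dens} proves Theorem B, and Section \ref{s:kash} proves Theorem A.

\section{Fixed points on singular formal schemes}\label{s:alg}

Let $(R,\m)$ be a complete Noetherian local $\cO$-algebra with finite residue field. Assume that $R$ is a domain of characteristic zero, of dimension $d+1$. Then $R$ is finite over a subring
\[A=\cO[[x_1,\dots,x_d]].\]
A \emph{point} of $R$ is an $\cO$-algebra homomorphism $R\to\overline\Z_\ell$. A set of points is \emph{dense} if no nonzero element of $R$ vanishes on it.

A Noetherian local domain is dominated by a discrete valuation ring. So we can fix a discrete valuation $\nu$ of $\Frac R$ with $\nu\ge0$ on $R$ and $\nu\ge1$ on $\m$. For an ideal $I$, put $\nu(I)=\min_{a\in I}\nu(a)$ and $I^{\rm sat}=\bigcup_j(I:\m^j)$. For an $\cO$-automorphism $\sigma$, let $I_\sigma$ be the ideal generated by all $\sigma(a)-a$.

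The first lemma is a form of a standard fact about analytic spread \cite{McA}.

\begin{lem}\label{l:spread}
If $K=(k_1,\dots,k_d)\subset\m$ and $g\in K^{\rm sat}$, then $\nu(g)\ge\nu(K)$.
\end{lem}

\begin{proof}
If $K=0$, then $g=0$. Otherwise assume that $\nu(k_1)=\nu(K)$, and let $B$ be the normalization of $R[k_2/k_1,\dots,k_d/k_1]$. Then $\nu\ge0$ on $B$. Since $R$ is excellent, the normalization is finite, so $\dim B/\m B\le d-1$. Since $R$ is universally catenary, the dimension formula gives, for every prime $\mathfrak q\supset\m B$,
\[\operatorname{ht}\mathfrak q=d+1-\operatorname{trdeg}(\kappa(\mathfrak q)/\kappa(\m))\ge2.\]
Hence for every prime $\mathfrak q$ of height one, some element of $\m$ is a unit in $B_{\mathfrak q}$. It follows that $g\in KB_{\mathfrak q}=k_1B_{\mathfrak q}$. As $B$ is normal, $g/k_1\in B$.
\end{proof}

\begin{thm}\label{t:alg}
There is a constant $c_0$ such that, for every $\cO$-automorphism $\sigma$ of $R$,
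\[\nu(I_\sigma^{\rm sat})\ge\nu(I_\sigma)-c_0.\]
\end{thm}

\begin{proof}
Choose $y\in R$ generating the separable extension $\Frac R/\Frac A$, and let $P\in A[Y]$ be its minimal polynomial. Choose $0\ne b\in A$ with $bR\subset A[y]$. Put
\[c=bP'(y)\ne0,\qquad c_0=\nu(c).\]
We may assume that $\nu(I_\sigma)>c_0$.

Let $K=(\sigma x_1-x_1,\dots,\sigma x_d-x_d)\subset I_\sigma$. By continuity, $\sigma a\equiv a\pmod K$ for all $a\in A$. Write $P(Y')-P(Y)=(Y'-Y)Q(Y,Y')$. Then
\[(\sigma y-y)\,Q(y,\sigma y)=P(\sigma y)\equiv\sigma(P(y))=0\pmod K.\]
For $u\in R$, write $bu=h(y)$ with $h\in A[Y]$. Then
\[b(\sigma u-u)\equiv h(\sigma y)-h(y)\pmod K,\]
and the right side is a multiple of $\sigma y-y$. So the element $\delta=bQ(y,\sigma y)$ satisfies
\[\delta I_\sigma\subset K,\qquad\delta\equiv c\pmod{I_\sigma}.\]
The congruence gives $\nu(\delta)=c_0$. If $f\in I_\sigma^{\rm sat}$, then $\delta f\in K^{\rm sat}$. Lemma \ref{l:spread} now gives $c_0+\nu(f)\ge\nu(K)\ge\nu(I_\sigma)$.
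\end{proof}

\begin{cor}\label{c:per}
Let $\Phi$ be an $\cO$-automorphism of $R$. Suppose that, for all $N\ge1$, the ring $R/I_{\Phi^N}$ is finite over $\cO$ and $(R/I_{\Phi^N})[1/\ell]$ is reduced. Then the $\Phi$-periodic points of $R$ are dense.
\end{cor}

\begin{proof}
Let $f$ vanish at all periodic points. By reducedness, its image in $R/I_{\Phi^N}$ is killed by a power of $\ell$. By finiteness, that image generates a module of finite length. Thus $f\in I_{\Phi^N}^{\rm sat}$ for all $N$.

For each $j$, some power $\Phi^N$ acts trivially on the finite ring $R/\m^j$, and then $\nu(I_{\Phi^N})\ge j$. So $\nu(f)\ge j-c_0$ for all $j$, and $f=0$.
\end{proof}

\section{Proof of de Jong's conjecture}\label{s:dJ}

De Jong reduced Theorem C to the case where $X_0$ is a smooth projective curve and $\rho|_{\pi_1(X)}$ is absolutely irreducible \cite[Theorem 2.17]{dJ}; see also \cite[1.1]{Gai}. By Burnside's argument, an absolutely irreducible linear group with finitely many traces is finite. Choose a stable lattice and pass to $\rho\oplus(\det\rho)^{-1}\oplus1$. It then suffices to prove the following, where $\Lambda=\F[[t]]$.

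\begin{prop}\label{p:dJ}
Let $C$ be a smooth projective geometrically connected curve over $\F_q$. Let $\rho\colon\pi_1(C)\to\SL_n(\Lambda)$ be continuous, with $n\ge3$. Then there is $N\geq1$ such that all eigenvalues of all elements of $\rho(\pi_1(C\otimes\overline\F_q))$ are $N$-th roots of unity.
\end{prop}

We attach an automorphic form to $\rho$ by following the proof of Piatetski-Shapiro's converse theorem \cite{CPS}, \cite[Appendice B]{Laf}. In characteristic $\ell$ there is no spectral decomposition, so we twist by a Galois representation with coefficients in a whole Hecke algebra on $\GL_{n-1}$. A supercuspidal condition at one place ensures that this representation exists. The idea of working with gamma factors in families comes from the local theory of Helm and Moss \cite{HM}.

We use Harder's theorem \cite{Har} that the cusp forms of a given level have a common support which is compact modulo the rational points and the centre. Its proof applies to coefficients in any $\Z[1/p]$-algebra.

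\subsection{Whittaker functions}
Let $F$ be the function field of $C$, $\A$ its ad\`ele ring, $O_x\subset F_x$ the completed local rings, and $d_x$ the degree of a place $x$. Put $m=n-1$ and embed $\GL_m$ in the upper left corner of $\GL_n$. Let $N_m$ and $N_n$ be the upper unipotent subgroups.

Enlarge $\cO$ so that it contains $\mu_p$ and $\sqrt q$. Fix a place $v$ with uniformizer $\varpi$. Fix a character $\psi\colon\A/F\to\mu_p$ that is trivial on $\varpi O_v$ but not on $O_v$.

Let $\cH=\bigotimes_x\cO[\SL_n]$ be the ring carrying a universal matrix $s_x\in\SL_n(\cH)$ for each place $x$. Map $\cH\to\Lambda$ by $s_x\mapsto\rho(\Fr_x)$. The domain $\cH\otimes_\cO\Ql$ has the cardinality of the continuum, and we fix an embedding of it in $\C$.

The ratios of the eigenvalues of $s_x$ in $\C$ are transcendental. So the unramified principal series $\Pi_x$ with Satake parameter $s_x$ is irreducible and generic. It has trivial central character. By Shintani's formula, it has a spherical $\psi_x$-Whittaker function $W_x$ with values in $\cH$ that takes the value $1$. We normalize $W_x(1)=1$ when $\psi_x$ is unramified.

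Let $I^+\subset\GL_m(O_v)$ be the pro-$p$ group of matrices that are upper unipotent modulo $\varpi$. It has the character
\[\chi(k)=\psi_v(k_{12}+\dots+k_{m-1,m}+\varpi^{-1}k_{m1}).\]
We use two standard facts \cite[\S9]{GR}, \cite{KL}.
\begin{itemize}
\item[(a)] The character $\chi$ is nontrivial on the intersection of $I^+$ with the unipotent radical of any proper parabolic subgroup of $\GL_m(F_v)$.
\item[(b)] An irreducible complex representation containing $\chi^{-1}$ is a simple supercuspidal. Its Langlands parameter is irreducible with Swan conductor $1$, so all its breaks equal $1/m$.
\end{itemize}

Take the right translates of a nonzero Whittaker function on $\GL_n(F_v)$ and restrict them to $\GL_m(F_v)$. By a theorem of Gelfand and Kazhdan, their span contains every Whittaker function with compact support modulo $N_m(F_v)$. This also holds in characteristic $\ell$ \cite[III.1]{Vig}.

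Apply this to the image of $W_v$ under $\cH\to\Lambda$, and to the function $uk\mapsto\psi_v(u)\chi(k)$ supported on $N_m(F_v)I^+$. We find $g_v\in\GL_n(F_v)$ such that
\[\xi(g)=\int_{I^+}\chi(k)^{-1}W_v(gkg_v)\,dk\qquad(\operatorname{vol}I^+=1)\]
has $\xi(1)$ nonzero in $\Lambda$.

Put $W=\xi\otimes\bigotimes_{x\ne v}W_x$ and $\widetilde W(g)=W(w_n\,{}^tg^{-1})$, where $w_n$ is the antidiagonal permutation matrix. Define $\cH$-valued functions on $\GL_n(\A)$ by
\[U(g)=\sum_{\beta\in N_m(F)\backslash\GL_m(F)}W(\beta g),\qquad
V(g)=\sum_{\beta\in N_m(F)\backslash\GL_m(F)}\widetilde W(\beta\,{}^tg^{-1}).\]
Over a function field these sums are finite for each $g$. Let $P$ be the standard parabolic subgroup of type $(m,1)$. Then $U$ is left invariant under $P(F)$, and $V$ is left invariant under ${}^tP(F)$. The $\psi$-Whittaker coefficient of $U$ is $W$ \cite[\S6]{CPS}.

\begin{prop}\label{p:UV}
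For $g\in\GL_n(\A^v)$, the elements $U(g)$ and $V(g)$ have the same image in $\Lambda$.
\end{prop}

The proof occupies the next three subsections. In them we replace $W$ by its right translate by $g$, so we must compare $U(1)$ and $V(1)$.

\subsection{The Hecke algebra}
Choose a finite set $S\ni v$ of places outside which $\psi_x$ is unramified and $g_x\in\GL_n(O_x)$. Put $C^\circ=C\setminus S$. Choose a compact open subgroup $J=I^+\times\prod_{x\ne v}J_x$ of $\GL_m(\A)$ such that each $J_x$ fixes $W$, and $J_x=\GL_m(O_x)$ for $x\notin S$.

Give $J$ volume $1$. The finite groups $\GL_m(F)\cap hJh^{-1}$ embed in $I^+$, so they are $p$-groups. Hence the $J$-orbits in $\GL_m(F)\backslash\GL_m(\A)$ have volumes in $p^{\Z}$.

Fix a central id\`ele $z$ of nonzero degree. Let $\mathcal C$ be the module of functions
\[\varphi\colon\GL_m(F)\backslash\GL_m(\A)/z^\Z\to\cO,\qquad\varphi(hk)=\chi(k_v)^{-1}\varphi(h)\quad(k\in J).\]
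By (a) these functions are cuspidal, so $\mathcal C$ is finite free over $\cO$.

If $\chi$ is nontrivial on $\GL_m(F)\cap J$, then $U(1)=V(1)=0$ and we are done. So assume that it is trivial there. Then there is $\varphi_0\in\mathcal C$ with support $\GL_m(F)z^\Z J$ and $\varphi_0(1)=1$.

Let $\TT\subset\End_\cO(\mathcal C)$ be generated by the spherical Hecke operators outside $S$. It is finite, flat and reduced over $\cO$. Its $\Ql$-points correspond to the cuspidal representations $\pi$ contributing to $\mathcal C$. Lafforgue attaches to each $\pi$ a representation $\sigma_\pi$ of $\pi_1(C^\circ)$, compatible with the local correspondence at every place \cite[VI.9, VII.5]{Laf}.

By (b), all breaks at $v$ of the reduction of $\sigma_\pi$ equal $1/m$. Swan conductors are integers, so this reduction is absolutely irreducible. It also has no invariants or coinvariants under wild inertia at $v$. By Chebotarev's theorem and Carayol's theorem \cite[Th\'eor\`eme 2]{Car}, the $\sigma_\pi$ are the specializations of one continuous representation
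\[\sigma\colon\pi_1(C^\circ)\to\GL_m(\TT).\]

\subsection{Universal identities}
For $\varphi\in\mathcal C$ put
\[Z_U(\varphi)=\sum_{d\in\Z}(\sqrt q\,T)^d\int_{|\det h|=q^{-d}}U(h)\varphi(h)\,dh,\]
where $h$ runs over $\GL_m(F)\backslash\GL_m(\A)$. Define $Z_V$ in the same way. The support properties of Whittaker functions give
\[Z_U\in(\mathcal C^\vee\otimes\cH)((T)),\qquad Z_V\in(\mathcal C^\vee\otimes\cH)((T^{-1})).\]
The constant terms of $Z_U(\varphi_0)$ and $Z_V(\varphi_0)$ are $U(1)$ and $V(1)$, multiplied by the same power of $p$. It therefore suffices to show that $Z_U=Z_V$ after base change to $\Lambda$.

Let $\mathcal B=\TT\otimes_\cO\cH$, which acts on $\mathcal C^\vee\otimes\cH$. Define the units
\begin{align*}
L&=\prod_{x\notin S}\det\bigl(1-T^{d_x}\,s_x\otimes\sigma(\Fr_x)\bigr)^{-1}\in\mathcal B[[T]],\\
L^*&=\prod_{x\notin S}\det\bigl(1-(qT)^{-d_x}(s_x\otimes\sigma(\Fr_x))^{-1}\bigr)^{-1}\in\mathcal B[[T^{-1}]].
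\end{align*}
Write $Z_U=L\,\Xi$ and $Z_V=L^*\,\Xi^*$.

Call a Laurent polynomial \emph{good} if its highest and lowest coefficients are units. A good polynomial is invertible as a Laurent series in $T$, and also in $T^{-1}$. It stays good under base change.

Let $\cF$ be a lisse sheaf of free modules on $C^\circ$, over a complete Noetherian semilocal ring with finite residue fields of characteristic $\ell$. Cohomology will be taken over $C^\circ\otimes\overline\F_q$. For $w\in S$, with inertia group $I_w$, put
\[e(\cF)=\det(-T\Fr\mid R\Gamma_c(\cF))^{-1},\qquad
\Delta_w(\cF)=\det(1-T^{-d_w}\Fr_w^{-1}\mid R\Gamma(I_w,\cF)).\]
The complex $R\Gamma(I_w,\cF)$ is represented by two copies of the projective module $\cF^{\ker(I_w\to\Z_\ell(1))}$, with Frobenius acting invertibly on both. So $\Delta_w$ is a ratio of good polynomials, compatibly with base change.

We use the trace formula for $L$-functions \cite[Fonctions $L$ mod $\ell^n$]{SGA}, Poincar\'e duality, and the triangle $R\Gamma_c\to R\Gamma\to\bigoplus_{\bar w}R\Gamma(I_{\bar w},-)$. Together they give Grothendieck's functional equation
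\begin{equation}\label{e:FE}
L(C^\circ,\cF,T)=e(\cF)\prod_{w\in S}\Delta_w(\cF)\cdot L(C^\circ,\cF^\vee,1/qT).
\end{equation}

View $s_w$ as an unramified representation of the Weil group at $w$. Define
\[\gamma=e(\sigma)^n\prod_{w\in S}\Delta_w(s_w\otimes\sigma)=\gamma_1/\gamma_2,\]
with $\gamma_1,\gamma_2\in\mathcal B[T^{\pm1}]$ good.

Finally, let $\mathfrak f\subset\mathcal B[T^{\pm1}]$ be the zeroth Fitting ideal of the finitely presented module
\[\mathcal N=\bigoplus_{w\in S}\bigl((s_w\otimes\sigma)^\vee\bigr)_{I_w}[T^{\pm1}]\big/(T^{d_w}-\Fr_w).\]
Coinvariants and Fitting ideals commute with base change. The ideal $\mathfrak f$ contains the good polynomial
\[D=\prod_{w\in S}\det(T^{d_w}-\Fr_w\mid(s_w\otimes\sigma)^\vee),\]
for any choice of Frobenius lifts.

\begin{lem}\label{l:aut}
For every $f\in\mathfrak f$, the series $f\,\Xi$ is a Laurent polynomial. Moreover $\gamma_2D\,\Xi^*=\gamma_1\cdot(D\,\Xi)$.
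\end{lem}

\begin{proof}
Since $\cH\subset\C$ and $\mathcal C$ is free, we may check both claims on a factorizable vector $\varphi\in\mathcal C\otimes\C$ in a cuspidal representation $\pi$.

Put $T=q^{-s}$. Unfold the integrals and use the unramified computation \cite{CPS}. Up to a common constant, this gives
\[\Xi(\varphi)=\prod_{w\in S}\Psi(s,W_w,W_{\varphi,w}),\qquad
\Xi^*(\varphi)=\prod_{w\in S}\Psi(1-s,\widetilde W_w,\widetilde W_{\varphi,w}).\]
Here $W_w$ now denotes the component of $W$ at $w$. The factors are the local Rankin--Selberg integrals, expanded in $T$ and in $T^{-1}$ respectively.

By \cite{JPSS}, the quotient $\Psi(s,W_w,W_{\varphi,w})/L(s,\Pi_w\times\pi_w)$ is a Laurent polynomial. Also, as rational functions,
\[\Psi(1-s,\widetilde W_w,\widetilde W_{\varphi,w})=\omega_{\pi_w}(-1)^{n-1}\gamma(s,\Pi_w\times\pi_w,\psi_w)\,\Psi(s,W_w,W_{\varphi,w}).\]
The signs multiply to $1$ over $S$. Let $\alpha_1,\dots,\alpha_n$ be the eigenvalues of $s_w$. By multiplicativity \cite{JPSS}, the $L$- and $\gamma$-factors of $\Pi_w\times\pi_w$ are obtained from those of $\pi_w$ by substituting $\alpha_iT^{d_w}$ for $T^{d_w}$ and multiplying over $i$.

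By local-global compatibility, the specialization of $\mathfrak f$ at $\pi$ is thus generated by $\prod_{w\in S}L(s,\Pi_w\times\pi_w)^{-1}$. This proves the first claim.

Local-global compatibility also gives $\gamma(s,\pi_w,\psi_w)=\mu_w\Delta_w(\sigma_\pi)$, where $\mu_w$ is a monomial in $T^{d_w}$. Comparing the functional equation of $\pi$ with \eqref{e:FE} gives $\prod_{w\in S}\mu_w=e(\sigma_\pi)$. Since $\prod_i\alpha_i=1$, we have
\[\gamma(s,\Pi_w\times\pi_w,\psi_w)=\mu_w^n\,\Delta_w(s_w\otimes\sigma_\pi).\]
So $\gamma$ specializes to $\prod_{w\in S}\gamma(s,\Pi_w\times\pi_w,\psi_w)$. This proves the second claim.
\end{proof}

\subsection{Specialization to characteristic $\ell$}
We now base change along $\cH\to\Lambda$ and keep the same notation. Put $B=\TT\otimes_\cO\Lambda$ and $\cF=\rho\otimes\sigma$. This is a lisse sheaf of free $B$-modules on $C^\circ$.

\begin{lem}\label{l:gal}
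Over $B$, the series $L$ and $L^*$ are Laurent polynomials, $L$ lies in the ideal generated by $\mathfrak f$, and $\gamma_2L=\gamma_1L^*$.
\end{lem}

\begin{proof}
The curve $C^\circ$ is affine. Since $\rho$ is unramified at $v$, the residual representations of $\cF$ and $\cF^\vee$ have no wild inertia coinvariants at $v$. So $R\Gamma_c(\cF)$ and $R\Gamma_c(\cF^\vee)$ are finite projective $B$-modules placed in degree $1$. Hence $L=\det(1-T\Fr\mid H^1_c(\cF))$, and similarly $L^*$ is a polynomial in $T^{-1}$.

View $H^1(\cF^\vee(1))=H^1_c(\cF)^\vee$ as a $B[T^{\pm1}]$-module, with $T$ acting as $\Fr$. Its Fitting ideal is $(L)$. Since $H^2_c(\cF^\vee(1))=0$, it surjects onto
\[\bigoplus_{\bar w\in S(\overline\F_q)}H^1(I_{\bar w},\cF^\vee(1))=\bigoplus_{\bar w}(\cF^\vee)_{I_{\bar w}}=\mathcal N\otimes_\cH\Lambda.\]
Fitting ideals grow under surjections, so $L\in\mathfrak fB[T^{\pm1}]$.

By \eqref{e:FE}, it remains to show that $e(\rho\otimes\sigma)=e(\sigma)^n$. The exponents of $T$ agree by the Grothendieck--Ogg--Shafarevich formula. For the coefficients we may pass to a finite local quotient of $B$. We then use Yasuda's extension of Laumon's product formula to such rings \cite{Ya1,Ya2}. For a lisse sheaf $\mathcal G$ of free modules on $C^\circ$, it reads
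\[\det(-\Fr\mid R\Gamma_c(\mathcal G))^{-1}=q^{(1-g_C)\operatorname{rk}\mathcal G}\prod_{x}\varepsilon_x(\mathcal G).\]
Here $g_C$ is the genus, and the local constants lie in a faithfully flat extension of the coefficient ring. For $\rho$ unramified at $x$ and of rank $n$, they satisfy
\[\varepsilon_x(\rho\otimes\mathcal G)=\varepsilon_x(\mathcal G)^n\det\rho(\Fr_x)^{a_x}\]
with $a_x\in\Z$. Our $\rho$ is unramified everywhere and has determinant $1$, so the equality follows.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{p:UV}]
Over $B$, the polynomial $L$ is a $\Lambda$-linear combination of elements of $\mathfrak f$. By Lemma \ref{l:aut}, $Z_U=L\,\Xi$ is therefore a Laurent polynomial. As Laurent series in $T^{-1}$, we then have
\[\gamma_2D\,Z_V=L^*\gamma_1\cdot(D\,\Xi)=\gamma_2L\cdot(D\,\Xi)=\gamma_2D\,Z_U.\]
Since $\gamma_2D$ is good, $Z_V=Z_U$.
\end{proof}

\subsection{Proof of Proposition \ref{p:dJ}}
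Return to the original $W$, and regard $U$ and $V$ as $\Lambda$-valued. Let $K_v\subset\GL_n(O_v)$ be a principal congruence subgroup of positive level that fixes $\xi$.

By block triangular decomposition, each element of $\GL_n(F)\cap K_v$ is the product of an element of ${}^tP(F)\cap K_v$ and an element of $P(F)\cap K_v$. So by Proposition \ref{p:UV}, the restriction of $U$ to $\GL_n(\A^v)$ is left invariant under $\GL_n(F)\cap K_v$. By weak approximation, it extends uniquely to a function
\[\Theta\colon\GL_n(F)\backslash\GL_n(\A)/K_v\to\Lambda.\]
At every $x\ne v$, this function is a spherical Hecke eigenfunction with Satake parameter $\rho(\Fr_x)$.

We check that $\Theta\ne0$. We have $N_n(\A)=N_n(F)N_n(\A^v)(N_n(F_v)\cap K_v)$. So if $U$ vanished on $\GL_n(\A^v)$, its Whittaker coefficient $W$ would vanish there too. This contradicts $\xi(1)\ne0$.

Choose a standard parabolic subgroup that is minimal among those along which $\Theta$ has nonzero constant term. Let $G'$ be its Levi subgroup, with $b$ blocks. After translation by an element of $\GL_n(O_v)$, the normalized constant term restricts to a nonzero cusp form $\Theta'$ on $G'(\A)$, spherical outside $v$.

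The Satake isomorphism gives integral extensions of spherical Hecke algebras outside $v$:
\[\cT_{\GL_n}\subset\cT_{G'}\subset\cT=\overline\F_\ell[Y_{x,i}^{\pm1}:x\ne v,\ 1\le i\le n].\]
Let $\Omega$ be an algebraic closure of $\F((t))$. The algebra $\cT_{\GL_n}$ acts on $\Theta'$ by the same $\Omega$-valued character $\theta$ as on $\Theta$. By integrality, we can extend $\theta$ to $\cT_{G'}/\operatorname{Ann}(\Theta')$ and then to $\cT$. The $\theta(Y_{x,i})$ are the eigenvalues of $\rho(\Fr_x)$.

Grade $\cT$ by $\Z^b$, giving $Y_{x,i}$ degree $d_x$ in the block containing $i$. Consider the spaces of cusp forms, of the level of $\Theta'$, supported where the determinants of the blocks have prescribed degrees. They are finite-dimensional and defined over $\overline\F_\ell$. Up to central translation there are only finitely many of them.

An element of $\cT_{G'}$ of degree zero preserves each of these spaces. So some nonzero polynomial in it, with coefficients in $\overline\F_\ell$, kills $\Theta'$. Hence $\theta$ maps it into $\overline\F_\ell$. By integrality, the same holds for all elements of $\cT$ of degree zero.

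Fix $x_0\ne v$, and choose $c_i\in\Omega$ with $c_i^{d_{x_0}}=\theta(Y_{x_0,i})$. The $c_i$ are $t$-adic units. The element $Y_{x,i}^{d_{x_0}}Y_{x_0,i}^{-d_x}$ has degree zero, so
\[\theta(Y_{x,i})=\zeta_{x,i}\,c_i^{d_x},\qquad\zeta_{x,i}\in\overline\F_\ell^\times.\]
Each $\zeta_{x,i}$ has degree at most $n$ over the local field $\F((t))(c_1,\dots,c_n)$. So all of them lie in one finite field, and $\zeta_{x,i}^N=1$ for a fixed $N$. By Chebotarev's theorem, $\rho(g)^N$ has eigenvalues $c_i^{N\deg g}$ for every $g\in\pi_1(C)$. Taking $\deg g=0$ proves Proposition \ref{p:dJ}, and hence Theorem C.\qed

\section{Density of arithmetic points}\label{s:dens}

Let $X_0$ be smooth and geometrically connected, and put $G=\pi_1(X)$. After enlarging $\F_q$, we may assume that the base point is rational and that $\Phi$ is the Frobenius at this point.

Let $\Rps$ be Chenevier's universal pseudodeformation ring of $\bar\rho$ over $\cO$. We recall the following facts from \cite{Che} and \cite[\S4]{EK22}.
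\begin{itemize}
\item The ring $\Rps$ is complete, local and Noetherian. It carries a universal continuous $r$-dimensional determinant of $G$, whose characteristic polynomial coefficients generate it topologically.
\item Its formation commutes with enlarging $\cO$. We have
\[\mathcal S_{\bar\rho}=\Hom_\cO(\Rps,\overline\Z_\ell)=\operatorname{Spm}(\Rps\otimes_\cO\Ql),\]
compatibly with the Zariski topologies.
\item A determinant over an algebraically closed field comes from a unique semisimple representation.
\end{itemize}
We also use Lafforgue's purity theorem \cite[VII.6, VII.7]{Laf}, completed in higher dimension in \cite{Del12}. It implies that an irreducible arithmetic local system descends to a pure sheaf of weight zero over some finite field.

Let $I_N\subset\Rps$ be the ideal generated by all $\Phi^N(a)-a$. We verify the two hypotheses of Corollary \ref{c:per}.

\begin{prop}\label{p:fin}
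The ring $\Rps/I_N$ is finite over $\cO$.
\end{prop}

\begin{proof}
Otherwise $(\Rps/I_N)\otimes_\cO\F$ has positive dimension. Normalizing a one-dimensional integral quotient gives a continuous $\Phi^N$-invariant homomorphism $\Rps\to\F'[[t]]$ with infinite image, where $\F'$ is finite. Put $K=\F'((t))$. Let $\rho=\bigoplus_a\rho_a^{m_a}$ be the associated semisimple representation of $G$ over $\overline K$, with the $\rho_a$ irreducible and distinct.

We claim that each $\rho_a$ is continuous and defined over a finite extension of $K$. Let $z(g)$ be a matrix entry of $\rho_a(g)$. By the Jacobson density theorem, some $u\in\overline K[G]$ maps to a suitable matrix unit under $\rho_a$ and to zero under the other constituents. Then
\[\det(1+Y\rho(ug))=(1+Yz(g))^{m_a}.\]
By Amitsur's formula \cite[\S1]{Che}, the coefficients on the left are continuous functions of $g$. They take values in the finite extension of $K$ generated by the coefficients of $u$. Write $m_a=\ell^sm'$ with $\ell\nmid m'$. The coefficient of $Y^{\ell^s}$ is $m'z(g)^{\ell^s}$, and the claim follows.

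The automorphism $\Phi^N$ permutes the classes of the $\rho_a$, so a power $\Phi^{N'}$ fixes each of them. Choose an intertwiner for $\rho_a$, and scale it to have determinant $1$ over a finite extension of $K$. It normalizes the order spanned by $\rho_a(G)$. The matrices of unit determinant that normalize this order form a compact group. So $\rho_a$ extends continuously to $\pi_1(X_0\otimes\F_{q^{N'}})=G\rtimes\widehat\Z$.

By Theorem C, each $\rho_a(G)$ is finite. The characteristic polynomials of the $\rho(g)$ thus have coefficients in $\F'$. Then the image of $\Rps$ lies in $\F'$, a contradiction.
\end{proof}

The next proposition extends \cite[\S8]{EK22} to arbitrary pseudodeformation rings, including their reducible points. Related weight arguments appear in \cite{Lit}.

\begin{prop}\label{p:red}
The ring $(\Rps/I_N)[1/\ell]$ is reduced.
\end{prop}

\begin{proof}
This ring is a finite $E$-algebra. So it suffices to show that, after any enlargement of $E$, every $E$-algebra map from it to the dual numbers $E[\epsilon]$ has image in $E$. Such a map gives a continuous $\Phi^N$-invariant pseudocharacter
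\[\tau=\tr\rho+\epsilon\tau'\colon E[G]\to E[\epsilon]\]
of dimension $r$, with $\rho$ semisimple and arithmetic. In characteristic zero a determinant is determined by its trace, so we must show that $\tau'=0$.

Enlarge $E$ and replace $N$ by a multiple. We may then assume that the constituents of $\rho$ are absolutely irreducible over $E$, and extend to pure sheaves of weight zero over $\F_{q^N}$. Let $J\subset E[G]$ be the kernel of $\rho$. The quotient $B=E[G]/J$ is a product of matrix algebras.

\emph{Step 1: $\tau'$ kills a power of $J$.}
Take $a\in J$ and $b\in E[G]$. Apply the pseudocharacter identity
\[\sum_{s\in S_{r+1}}\operatorname{sgn}(s)\,\tau_s(a_1,\dots,a_{r+1})=0\]
to $(a,\dots,a,ab)$. Here $\tau_s$ is the product of the values of $\tau$ along the cycles of $s$. Every cycle contributes a multiple of $\epsilon$, so only the $(r+1)$-cycles survive. We get $\tau'(a^{r+1}b)=0$.

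Thus $a^{r+1}$ lies in the two-sided ideal $\{u:\tau'(uE[G])=0\}$ for every $a\in J$. By the Nagata--Higman theorem, this ideal contains some power $J^k$.

\emph{Step 2: $\tau'$ kills $J$.}
Let $C_i$ be the space of continuous functions $G\to E$ whose linear extension kills $J^i$. The group $G$ acts on it by right translation, and $\Phi^N$ acts by conjugation. Both $B$ and $C_1=B^\vee$ define pure sheaves of weight zero.

For a $G$-module $Q$, the space $\Hom_G(B,Q)$ is the part of $Q$ killed by $J$. Apply $\Hom_E(B,-)$ to the sequence $0\to C_1\to C_2\to C_2/C_1\to0$, and take $G$-invariants. The connecting map is then a Frobenius-equivariant injection
\[C_2/C_1\hookrightarrow H^1(G,\Hom_E(B,C_1)).\]
The cocycles that occur are continuous, because $C_2$ consists of continuous functions and $C_1$ is finite-dimensional. So we may take the target to be $H^1(X,\Hom_E(B,C_1))$. This space is finite-dimensional. It has weights $\ge1$ because $X$ is smooth \cite[3.3.5]{Del}.

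For $\phi\in C_{i+1}$, consider the multilinear form $(a_1,\dots,a_i)\mapsto\phi(a_1\cdots a_i)$ on $J\times\dots\times J$. In each variable separately it lies in the subspace $C_2/C_1\subset J^\vee$. This gives an equivariant injection
\[C_{i+1}/C_i\hookrightarrow(C_2/C_1)^{\otimes i}.\]
Hence $C_k/C_1$ is finite-dimensional with weights $\ge1$. Since $\tau'\in C_k$ is fixed by $\Phi^N$, it lies in $C_1$.

\emph{Step 3.}
Now $\tau$ factors through $B$. For an idempotent $e\in B$, the pseudocharacter identity gives $\prod_{j=0}^r(\tau(e)-j)=0$. Hence $\tau'(e)=0$. A central linear form on a product of matrix algebras that kills all idempotents is zero.
\end{proof}

\begin{thm}\label{t:dens}
Let $\mathfrak p\subset\Rps$ be a prime ideal that does not contain $\ell$ and is stable under a power of $\Phi$. Then the arithmetic points of $\Rps/\mathfrak p$ are dense.
\end{thm}

\begin{proof}
The conclusions of Propositions \ref{p:fin} and \ref{p:red} pass to quotients, since a quotient of a finite product of fields is reduced. So Corollary \ref{c:per} applies.
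\end{proof}

\begin{proof}[Proof of Theorem B]
A power of $\Phi$ stabilizes each irreducible component of $Z$, so we may assume that $Z$ is irreducible. Let $f\in\Rps\otimes\Ql$ vanish at the arithmetic points of $Z$. Enlarge $\cO$ and scale $f$, so that $f\in\Rps$ and the ideal of $Z$ is generated by a prime $\mathfrak p\subset\Rps$. Theorem \ref{t:dens} gives $f\in\mathfrak p$.
\end{proof}

\section{Proof of Theorem A}\label{s:kash}

\subsection{Reformulation of (3)}
Let $j\colon f^{-1}(\mathbb G_m)\to X$ and $i\colon f^{-1}(0)\to X$ be the inclusions. We normalize $\Psi_f$ to preserve perversity. An open subgroup of inertia acts on $\Psi_fM$ through the $\ell$-adic tame character. The monodromy filtration is that of $N$, the logarithm of the unipotent part of this action.

Every finite separable extension of the henselian local field at $0$ comes from a map of pointed smooth curves that is \'etale off the marked point. Pull back along this map and compose with a local coordinate. This preserves the semisimplicity of $j^*M$, and changes $(\Psi_fM,N)$ only by scaling $N$. So we may assume that inertia acts through $\Z_\ell(1)$.

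Each generalized eigenspace of $\Psi_fM$ is then the unipotent nearby cycle sheaf of a twist of $j^*M$ by a rank one local system from $\mathbb G_m$. Such twists are semisimple. It is therefore enough to prove (3) for the unipotent part $\Psi^{\rm un}_fM$, for all semisimple $M$.

Put $Q_a=\ker N\cap\im N^a\subset\Psi_f^{\rm un}M$. The graded object of the monodromy filtration is a sum of copies of the primitive parts $Q_a/Q_{a+1}$ \cite[1.6]{Del}.

Let $\mathcal J_a$ be the local system $\Z_\ell[u]/(u-1)^a$ on $\mathbb G_m$, on which a generator of $\Z_\ell(1)$ acts as $u$. For perverse $P$ we have $\pH^{-1}(i^*j_*P)=\ker(N\mid\Psi_f^{\rm un}P)$. We also have $\Psi_f^{\rm un}(P\otimes f^*\mathcal J_a)=\Psi_f^{\rm un}P\otimes\mathcal J_a$. Computing the kernel of $N$ on a tensor product with a Jordan block gives Beilinson's description
\begin{equation}\label{e:Q}
Q_a=\im\Bigl(\pH^{-1}\bigl(i^*j_*(j^*M\otimes f^*\mathcal J_{a+1})\bigr)\to\pH^{-1}(i^*j_*j^*M)\Bigr).
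\end{equation}
The map is induced by $\mathcal J_{a+1}\to\mathcal J_1$. So (3) reduces to the following statement.
\begin{itemize}
\item[(3$'$)] For each $a\ge0$, the perverse sheaf $Q_a/Q_{a+1}$ defined by \eqref{e:Q} is semisimple.
\end{itemize}

\subsection{Reduction to $k=\overline\F_p$}
This is the standard specialization argument noted in \cite[1.7]{Dri}. We recall it.

Choose an $\cO$-model of $M$. On each variety $Y'$ involved, choose a stratification with smooth connected strata. On each stratum, choose finitely many irreducible lisse $\F$-sheaves. Let $D'(Y')\subset D^b_c(Y',\cO)$ consist of the complexes $K$ such that the cohomology sheaves of $K\otimes^L\F$ are, on each stratum, iterated extensions of the chosen sheaves.

The choices can be made so that $M\in D'(X)$, and so that these categories are preserved by perverse truncation, by intermediate extension from strata, and by the direct and inverse images occurring in (1), (2) or (3$'$). Tensoring with $f^*\mathcal J_a$ preserves them automatically.

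These finitely many data are defined over a finitely generated $\F_p$-algebra. By Deligne's generic base change theorem, specialization at a general $\overline\F_p$-point $s$ gives equivalences $D'(Y')\simeq D'(Y'_s)$. They respect the functors above, Chern classes, and the perverse $t$-structures. This is \cite[6.1.8--6.1.10]{BBD}; the equivalences are set up in arbitrary characteristic in \cite[\S4]{Dri}.

After inverting $\ell$, the hearts are closed under subquotients in the full categories of perverse sheaves. So the equivalences also respect semisimplicity. We may therefore assume that $k=\overline\F_p$.

\subsection{Families of perverse sheaves}
Let $A\subset R$ be as in Section \ref{s:alg}. A property holds for \emph{general} points of $R$, or of $A$, if it holds outside the zero set of some nonzero element. Every nonzero element of $R$ divides a nonzero element of $A$, so the two notions are compatible. A dense set of points stays dense when we keep only its general members.

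We adapt the constructibility arguments of \cite[\S3]{Dri}. To avoid sheaves over the singular ring $R$, we work over the regular ring $A$ and remember the action of $R$.

We use the category $D^b_c(Y,A)$ of adic complexes, with its six operations and its standard $t$-structure \cite[Theorems 6.3, 7.2]{Eke}; see also \cite[Appendix A]{GL} and \cite[\S\S6.5--6.7]{BS}. On the strata of some stratification, the cohomology sheaves of an object are lisse. That is, they are given by continuous representations on finite $A$-modules. The complexes $R\Hom(K,K')$ are perfect over $A$.

A point $y$ of $A$ gives a specialization $K_y=K\otimes^L_{A,y}\Ql\in D^b_c(Y,\Ql)$. The point factors through a finite extension of $\cO$, which is a perfect $A$-module. Hence specialization commutes with the six operations. Generic freeness then gives two facts, for fixed $K,K'$ and general $y$:
\begin{itemize}
\item[(F1)] Specialization of $K$ commutes with the standard truncations.
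\item[(F2)] $\Hom(K,K')\otimes_{A,y}\Ql=\Hom(K_y,K'_y)$.
\end{itemize}

Let $\mathcal D(Y)$ be the triangulated category obtained from $D^b_c(Y,A)$ by tensoring all morphism groups with $\Frac A$. Any finite diagram in $\mathcal D(Y)$ can be specialized at general $y$.

\begin{lem}\label{l:t}
Define ${}^p\mathcal D^{\le0}$ and ${}^p\mathcal D^{\ge0}$ by requiring the corresponding perversity condition on $K_y$ for general $y$. This is a $t$-structure on $\mathcal D(Y)$. Its truncations commute with general specialization.
\end{lem}

\begin{proof}
Orthogonality follows from (F2). We construct truncation triangles by Noetherian induction, as in \cite[1.4.10]{BBD}. We may take $Y$ reduced. Let $j\colon Y^\circ\to Y$ be a nonempty smooth open subset, of pure dimension $e$, on which $K$ is lisse. Let $i$ be the inclusion of the complement.

Let $K_1$ be the fibre of $K\to j_*\tau_{>-e}j^*K$. By induction, there is a truncation triangle $L'\to i^*K_1\to L''$. Let $K'$ be the fibre of $K_1\to i_*L''$, and let $K''$ be the cone of $K'\to K$. Then
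\[j^*K'=\tau_{\le-e}j^*K,\quad i^*K'=L',\quad j^*K''=\tau_{>-e}j^*K,\quad i^!K''=L''.\]
By (F1), for general $y$ the triangle $K'_y\to K_y\to K''_y$ is the perverse truncation triangle of $K_y$.
\end{proof}

A \emph{family} on $Y$ is an object $K\in\mathcal D(Y)$ with a $\Frac A$-algebra homomorphism $\Frac R\to\End(K)$. Morphisms of families are required to be $R$-linear.

The ring $R$ is generically \'etale over $A$. So for general $y$, the algebra
\[R\otimes_{A,y}\Ql=\prod_{x|_A=y}\Ql\]
acts on $K_y$ and decomposes it as $\bigoplus_xK_x$. This defines $K_x$ for general points $x$ of $R$.

Direct and inverse images, and tensor products with fixed local systems, take families to families. So do perverse truncations, and kernels, cokernels and images of morphisms of perverse families. All these operations commute with $K\mapsto K_x$ for general $x$.

Call a complex \emph{semisimple} if it is a direct sum of shifted simple perverse sheaves.

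\begin{lem}\label{l:gen}
Let $\Sigma$ be a dense set of points of $R$.
\begin{itemize}
\item[(a)] If a morphism of families $u\colon K\to K'$ has $u_x=0$ for general $x\in\Sigma$, then $u=0$.
\item[(b)] If a morphism of perverse families is an isomorphism at general $x\in\Sigma$, then it is an isomorphism.
\item[(c)] If $K_x$ is semisimple for general $x\in\Sigma$, then $K_x$ is semisimple for general $x$.
\end{itemize}
\end{lem}

\begin{proof}
(a) After inverting a nonzero element of $A$, the module $\Hom(K,K')$ is finite free over the corresponding localization of $R$, acting through $K'$. By (F2), its fibre at a general point $x$ over $y$ is $\Hom(K_y,K'_x)$. Since $u$ is $R$-linear, its image in this fibre is the projection $K_y\to K_x$ followed by $u_x$. So the coordinates of $u$ vanish on a dense set, and $u=0$.

(b) Apply (a) to the identity maps of the kernel and the cokernel.

(c) By (a), the maps ${}^p\tau_{>a}K\to({}^p\tau_{\le a}K)[1]$ vanish. So $K$ is the sum of its shifted perverse cohomology objects, and we may assume that $K$ is perverse.

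We use Noetherian induction, with $j$ and $i$ as in Lemma \ref{l:t} and $Y^\circ$ connected. Put
\[K_1=\im(\pH^0j_!j^*K\to K),\qquad K_2=i_*\pH^0i^!K.\]
For general $x$, the perverse sheaf $K_x$ is semisimple if and only if three conditions hold:
\begin{itemize}
\item $K_{1,x}\oplus K_{2,x}\to K_x$ is an isomorphism;
\item $K_{2,x}$ is semisimple;
\item $j^*K_x$ is semisimple.
\end{itemize}
They are clearly necessary. For sufficiency, note that under the first condition $K_{1,x}$ has no subobject or quotient supported off $Y^\circ$. It therefore equals $j_{!*}j^*K_x$.

The first condition passes from $\Sigma$ to general points by (b), and the second does so by induction.

For the third, $j^*K$ is given by a representation of $\pi_1(Y^\circ)$ on a finite free module $H$ over some $R'=R[1/a]$. Let $B\subset\End_{R'}(H)$ be the subalgebra that the group generates. After localizing further, $B$ and $\End_{R'}(H)/B$ are free. Then $B_x$ is the subalgebra of $\End(H_x)$ generated by the group. In characteristic zero, $H_x$ is semisimple if and only if the form $\tr(bb'\mid H_x)$ is nondegenerate on $B_x$. This is the nonvanishing at $x$ of a fixed element of $R'$. By hypothesis that element is nonzero, so the condition holds for general $x$.
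\end{proof}

\subsection{End of the proof}
We may assume that $M$ is simple. Write $M=\iota_{!*}\mathcal L[e]$, where $\iota\colon X^\circ\to X$ is a smooth connected locally closed subvariety of dimension $e$, and $\mathcal L$ is irreducible of rank $r$. Choose $\F_q$ over which the varieties, the morphisms and the line bundle are defined.

Apply Section \ref{s:dens} to $G=\pi_1(X^\circ)$ and to the reduction $\bar\rho$ of $\mathcal L$. A point $x$ of $\Rps$ gives a semisimple local system $\mathcal L_x$, and we put $M_x=\iota_{!*}\mathcal L_x[e]$. Let $x_0$ be the point corresponding to $\mathcal L$.

\emph{The orbit closure.}
Put $\mathfrak p_N=\bigcap_{a\in\Z}\ker(\Phi^{Na}x_0)$. Choose $N$ such that $\mathfrak p_N$ is maximal among these ideals. The ideal $\mathfrak p_N$ is radical, and $\Phi^N$ permutes its minimal primes. Let $\mathfrak q$ be a minimal prime of $\mathfrak p_N$ contained in $\ker x_0$. It is stable under some $\Phi^{N'}$, so $\mathfrak p_N\subset\mathfrak q\subset\mathfrak p_{N'}$. By maximality, $\mathfrak p_N=\mathfrak q$ is prime.

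Let $R=\Rps/\mathfrak p_N$. Two sets of points of $R$ are dense. The orbit $\{\Phi^{Na}x_0\}_{a\in\Z}$ is dense by construction. The set $\Sigma$ of arithmetic points is dense by Theorem \ref{t:dens}.

\emph{A family through $M$.}
Let $\rho$ be the semisimple representation of $G$ over $\overline{\Frac R}$ attached to the universal determinant. Its trace $\tau\colon G\to R$ is continuous. Since $\mathcal L$ is irreducible, there are $g_1,\dots,g_{r^2}\in G$ such that $\Delta=\det(\tau(g_ag_b))$ is nonzero at $x_0$. So the $\rho(g_a)$ form a basis of the matrix algebra.

Let $\mathcal E$ be the $R$-span of $\rho(G)$, with $G$ acting by left multiplication. The map $u\mapsto(\tr(u\rho(g_a)))_a$ embeds $\mathcal E$ in $R^{r^2}$. So $\mathcal E$ is finite over $R$. The action of $G$ is continuous, by the continuity of $\tau$ and the Artin--Rees lemma. Thus $\mathcal E$ is a lisse $A$-sheaf on $X^\circ$ with an action of $R$.

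The module $\mathcal E[1/\Delta]$ is free on the $\rho(g_a)$. In this basis, the action of $G$ is computed from $\tau$ by Cramer's rule. The same formulas hold at each point $x$ with $\Delta(x)\ne0$. At such a point $\mathcal L_x$ is irreducible and $\mathcal E\otimes_{R,x}\Ql\cong\mathcal L_x^{\oplus r}$. Hence the perverse family
\[\mathcal M=\im\bigl(\pH^0\iota_!\mathcal E[e]\to\pH^0\iota_*\mathcal E[e]\bigr)\]
satisfies $\mathcal M_x\cong M_x^{\oplus r}$ for general $x$.

\emph{Transfer from arithmetic points.}
For general $x\in\Sigma$, the local system $\mathcal L_x$ is irreducible and arithmetic. By Lafforgue's theorem and \cite[5.3.2]{BBD}, $M_x$ comes from a pure perverse sheaf over a finite field. So $M_x$ satisfies (1) and (2) by \cite[5.3.8, 5.4.5, 5.4.10]{BBD}. It satisfies (3$'$) by Gabber's theorem that the graded nearby cycles are pure \cite[5.1.2]{BB}, together with \cite[5.3.8]{BBD}.

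Now trivialize the Tate twist and apply Lemma \ref{l:gen}:
\begin{itemize}
\item for (1), apply (c) to $f_*\mathcal M$;
\item for (2), apply (b) to $\eta^i\colon\pH^{-i}f_*\mathcal M\to\pH^if_*\mathcal M$;
\item for (3$'$), apply (c) to the family $Q_a/Q_{a+1}$ obtained from $\mathcal M$ by \eqref{e:Q}.
\end{itemize}
In each case the assertion holds for $M_x$ at general $x$. The orbit of $x_0$ is dense, so the assertion holds at some point $x$ of this orbit.

For such $x$, the sheaf $M_x$ is the transport of $M$ by an element of $\operatorname{Gal}(k/\F_q)$. This element acts compatibly on $X$, $Y$, $f$ and the line bundle. The assertion therefore holds for $M$ itself. This proves Theorem A.\qed

\end{document}
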